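\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remks}[thm]{Remarks}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}\newcommand{\Gm}{\mathbb G_m}
\newcommand{\sA}{\mathcal A}\newcommand{\sB}{\mathcal B}\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}\newcommand{\sL}{\mathcal L}\newcommand{\sM}{\mathcal M}
\newcommand{\sN}{\mathcal N}\newcommand{\sO}{\mathcal O}\newcommand{\sR}{\mathcal R}
\newcommand{\sX}{\mathcal X}\newcommand{\sHom}{\mathcal{H}om}
\DeclareMathOperator{\DM}{DM}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
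\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Mod}{Mod}\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title{Hecke modifications with modulus and finite-dimensional cells}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}\emph{Abstract.}
Assume the Lefschetz standard conjecture over $\C$, which follows from the Hodge
conjecture. We show that every affine variety in characteristic zero, however
singular, has a cellular filtration whose relative mixed motives are
finite-dimensional in the sense of Kimura and O'Sullivan. This lifts the basic lemma of
Beilinson and Nori from cohomology to Voevodsky motives. It comes from a motivic Morse
theorem: a rational function with $m$ critical points, all nondegenerate, defines a
relative motive whose $(m+1)$-st exterior power vanishes after a shift. The proof uses
the Langlands correspondence for $\GL_n$ with a modulus.
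\end{quote}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The duality theorems of Krishna--Majumder \cite{KM} give a cohomological form of class
field theory with modulus. On a curve, that theory rests on a geometric fact: the
effective divisors of large degree in a ray class form an affine space. The same fact,
without modulus, makes the motive of a curve finite-dimensional, and so lets cohomology
control cycles. This paper uses a version of the fact for bundles of rank $n$ to prove
finiteness statements for motives in every dimension. We work in characteristic zero,
under the following hypothesis.

\medskip
\noindent{\bf (B)} \emph{The Lefschetz standard conjecture holds for smooth projective
complex varieties.}

\subsection{The basic lemma for motives}
For a closed subset $Y$ of a variety $X$, let $h(X,Y)$ be the cohomological Voevodsky
motive of the pair. Following Kimura \cite{Ki} and O'Sullivan, a dualizable motive $M$
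is \emph{even} if $\wedge^mM=0$ for some $m$, and \emph{odd} if $\Sym^mM=0$ for some
$m$. The shift $[1]$ exchanges the two notions.

Let $X$ be affine of dimension $n$. The basic lemma of Beilinson \cite{Be} and Nori
\cite{No} says that any closed subset of smaller dimension lies in another one, $Y$,
such that $H^*(X,Y)$ is concentrated in degree $n$. Thus some exterior power of
$h(X,Y)[n]$ has no cohomology. Our main result is that, for suitable $Y$, this exterior
power is itself zero.

\begin{thm}\label{thm:cells}
Assume {\rm(B)}. Let $X$ be an affine variety of dimension $n$ over a field of
characteristic zero, and let $Z\subset X$ be closed of dimension $<n$. There is a
closed subset $Y\supset Z$ of dimension $<n$ such that $h(X,Y)[n]$ is even. If
$X\subset\A^N$ is smooth of pure dimension $n$ and $Z=\emptyset$, one can take for $Y$
a general hyperplane section.
\end{thm}

\subsection{Morse functions}
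In topology, a Morse function with $m$ critical points builds a space from $m$ cells.
We deduce Theorem~\ref{thm:cells} from a motivic counterpart of this.

\begin{thm}\label{thm:morse}
Assume {\rm(B)}. Let $\bar X$ be a smooth connected projective variety of dimension
$n$ over an algebraically closed field of characteristic zero. Let $f$ be a nonconstant
rational function with divisor of zeros $D_0$ and divisor of poles $D_\infty$. Suppose
that $D_0+D_\infty$ has simple normal crossing support, and that $f$ has exactly $m$
critical points off this support, all nondegenerate. Then
\[
\wedge^{m+1}\bigl(h(\bar X\setminus D_\infty,\,D_0\setminus D_\infty)[n]\bigr)=0 .
\]
\end{thm}

\subsection{Cellular filtrations}
Iterating Theorem~\ref{thm:cells} gives the following.

\begin{cor}\label{cor:filt}
Assume {\rm(B)}. An affine variety $X$ of dimension $n$ in characteristic zero has a
filtration $\emptyset=X_{-1}\subset X_0\subset\dots\subset X_n=X$ by closed subsets,
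with $\dim X_i\le i$, such that each $M_i=h(X_i,X_{i-1})[i]$ is even. Moreover:
\begin{enumerate}
\item the homologically trivial endomorphisms of $M_i$ form a nilpotent ideal;
\item for every mixed Weil cohomology $H$, one has $H^j(X_i,X_{i-1})=0$ when $j-i$ is
odd, and $\sum_j\dim H^j(X_i,X_{i-1})$ is independent of $H$.
\end{enumerate}
\end{cor}

\begin{remks}
(1) Theorem~\ref{thm:cells} would follow at once from the conjecture that realization
is conservative on mixed motives. Bondarko \cite{Bo} used this for hyperplane sections
of smooth affine varieties. That conjecture concerns rational equivalence and higher
Chow groups, whereas (B) concerns only cohomology classes of cycles.

(2) Ayoub \cite{Ay2} conjectured that motivic nearby cycles are conservative, and
deduced that all motives are Schur finite. Our argument passes through a form of his
conjecture (Proposition~\ref{prop:nil}). Schur finiteness is weaker than evenness, and
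does not formally give (1) or (2) of Corollary~\ref{cor:filt}.

(3) The results are conditional on (B), which enters only through
Lemma~\ref{lem:lift}. They also stop short of Kimura's conjecture for projective
varieties, because an extension of an even motive by an odd one need not be
finite-dimensional. We do not use the recent proof of Bloch's conjecture \cite{OA}.
\end{remks}

\subsection{Layout of the paper}
Section~\ref{sec:prelim} collects the formalism. In \S\,\ref{sec:hecke} we treat open
subsets of the line, with coefficients in a limit of even pure motives. Symmetric
powers of such coefficients are cut out of spaces of Hecke modifications, and the
modulus makes those spaces acyclic. In \S\,\ref{sec:nil} we show that such limits
generate all motives, and deduce that nearby cycles detect tensor nilpotence. The main
results are proved in \S\,\ref{sec:main} by multiplicative convolution.

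\subsection{Notation}
Extension of the ground field or of the coefficient field is faithful on constructible
motives, and each variety is defined over a countable field. So we take coefficients in
$\Lambda=\overline\Q$. Apart from $\C$ and the finite fields of \S\,\ref{sec:aut},
ground fields are countable extensions of $\overline\Q$, embedded in $\C$ when we take
realizations.

We write $\DM(S)$ for the symmetric monoidal stable $\infty$-category of motives over
$S$, with its six operations \cite{CD}. The functors $\Gamma$ and $\Gamma_c$ are the
direct images to the ground field. A \emph{Chow motive} over $S$ is a direct summand of
a finite sum of objects $p_*\Lambda(j)[2j]$, with $p$ projective from a smooth variety.
A map $z$ is \emph{$\otimes$-nilpotent} if $z^{\otimes m}=0$ for some $m$.

\section{Nearby cycles and symmetric powers}\label{sec:prelim}
This section recalls the properties of motives that we use, and fixes the class of
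coefficients for \S\,\ref{sec:hecke}.

\subsection{General facts}
Betti realization commutes with the six operations \cite{Ay3}. Over $\C$ it carries
functorial mixed Hodge structures \cite{Hu}. Direct images satisfy the K\"unneth
formula \cite{JY}. Restriction to the points of a scheme is conservative \cite{CD}.

Constructible motives have a weight structure whose heart consists of the Chow motives.
The functors $p_*$ and $p^!$ preserve weights $\ge0$, and so does $\otimes$ over a
field \cite{He}. Maps between Chow motives over $S$ are cycles on fibre products over
$S$ \cite{Ji}.

Even objects are stable under sums, summands, tensor products and duals. The
homologically trivial endomorphisms of an even object over a connected smooth variety
form a nilpotent ideal \cite[Prop.~9.1.14]{AK}. Under (B), homological and numerical
equivalence agree over $\C$ \cite{Kl}, so homological motives form a semisimple abelian
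category \cite{Ja}.

\subsection{Nearby cycles}
Let $O=F[s]_{(s)}$, with generic point $\eta$ and closed point $\sigma$. For an
$O$-scheme $X$ of finite type, let $\Psi\colon\DM(X_\eta)\to\DM(X_\sigma)$ be Ayoub's
total nearby cycles functor. See \cite[Ch.~3]{Ay1}, and \cite{Ay4,Pr} for the
$\infty$-categorical version.
\begin{enumerate}
\item[(N1)] $\Psi$ preserves colimits and constructibility. It commutes with smooth
pullback, extension of $F$ and proper direct image. There are maps $p_!\Psi\to\Psi p_!$
and $\Psi p_*\to p_*\Psi$, compatible with $p_!\to p_*$.
\item[(N2)] $\Psi$ commutes with external products. In particular,
$\Psi\colon\DM(F(s))\to\DM(F)$ is symmetric monoidal, and is left inverse to base
change.
\item[(N3)] For $\sF$ on $X$ there is a natural map $\sF_\sigma\to\Psi\sF_\eta$. Its
cone is the motive of \emph{vanishing cycles}. It is zero where $(X,\sF)$ is \'etale
locally a constant family. A constructible motive on a smooth curve is dualizable if
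and only if it has no vanishing cycles \cite[Thm.~B]{Pr}.
\end{enumerate}

\subsection{Symmetric powers}
Let $U\subset\A^1$ be open and put $T_d=\Sym^dU$. For $\sF$ on $U$, let $\sF^{(d)}$ be
the $S_d$-invariant part of the direct image of $\sF^{\boxtimes d}$ on $T_d$. For $\sF$
on $T_d$ and $\sF'$ on $T_{d'}$, let $\sF*\sF'$ be the direct image of
$\sF\boxtimes\sF'$ on $T_{d+d'}$. Both operations commute with $\Psi$.

Let $a$ be a rational point of $U$, and let $j$ be the inclusion into $T_d$ of the
divisors not containing $a$. Put $\Phi_a(\sF)=\Gamma_c(T_d,j_*j^*\sF)$. The K\"unneth
formula gives
\begin{equation}\label{eq:Phi}
\Phi_a(\sF*\sF')=\Phi_a(\sF)\otimes\Phi_a(\sF'),\qquad
\Phi_a(\sF^{(d)})=\Sym^d\Phi_a(\sF).
\end{equation}

\begin{defn}
A motive $V$ over a connected smooth variety $U$ is \emph{standard} if it is even, has
realization in degree $0$, and is a direct summand of $p_*\Lambda(j)[i]$ for some smooth
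projective $p\colon\sX\to U$ and some $i,j$.
\end{defn}

\section{Hecke modifications with modulus}\label{sec:hecke}
In this section we prove the following statement about the line. Let
$S\subset\PP^1_O$ be the closure of a finite set of closed points of $\PP^1_\eta$
containing $\infty$. Put $U=\PP^1_O\setminus S$ and $c=\deg S$.

\begin{prop}\label{prop:line}
Assume {\rm(B)}. If $V$ is standard on $U_\eta$ and $a\in U_\sigma(F)$, then
$\Phi_a(\Psi V)$ is odd.
\end{prop}

\subsection{The moduli spaces}
Fix $n\ge1$ and $e>4n^3c$. Our modulus is $N=3nS$. Let $G$ be the Weil restriction of
$\GL_n$ from $N$ to $O$. It is open in an affine space over $O$.

Let $\mathrm{Hk}$ classify pairs $(M,\varphi)$, where $M$ is a bundle of rank $n$ and
degree $e$ on $\PP^1$, and $\varphi\colon\sO^n\to M$ is an isomorphism along $N$. The
divisor of $\det\varphi$ defines a projective morphism $\mathrm{Hk}\to T_e$. Such an $M$
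is globally generated, and $h^0(M)=e+n$.

Let $Q$ classify globally generated bundles $M$ of this rank and degree, together with
a basis of $H^0(M)$ and a trivialization $\lambda\colon M|_N\cong\sO_N^n$. It is
quasi-projective, with commuting actions of $G$ and $P=\GL_{e+n}$. Let $\tilde Q$ be the
open subset of $Q\times\A^{n(e+n)}$ that records in addition a map $\varphi$ as above.
Then
\[
\tilde Q\longrightarrow \mathrm{Hk}\times G,\qquad
(M,\text{basis},\lambda,\varphi)\longmapsto(M,\varphi,\lambda\circ\varphi|_N)
\]
is a $P$-torsor.

Call a $P$-scheme $Z$ of finite type over $Q$ \emph{admissible} if it has a
$P$-linearized ample line bundle. For such $Z$, put
\[
W'_Z=Z\times_Q\tilde Q,\qquad W_Z=W'_Z/P,\qquad
f_Z\colon W_Z\to T_e\times G,\qquad K_Z=f_{Z!}\Lambda .
\]
If $Z$ is smooth, so is $W_Z$. If $Z$ is projective over $Q$, then $f_Z$ is projective.
We use the same notation over the fibres of $\Spec O$.

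\subsection{A vanishing lemma}
The next lemma is a geometric form of the Godement--Jacquet argument \cite{GJ}. For
$n=1$ it is the fact about ray classes recalled in the introduction.

\begin{lem}\label{lem:van}
Work over $F$. Let $Z$ be admissible and projective over $Q$. Let $\sF$ be a
constructible motive on $W_Z$ whose pullback to $W'_Z$ is also the pullback of a
constructible motive $\sG$ on $Z$. Then $\Phi_a$ kills the fibre of $f_{Z*}\sF$ at the
generic point of $G$.
\end{lem}
\begin{proof}
Let $J$ denote, on each of our spaces, the inclusion of the locus where $\varphi(a)$ is
invertible. Let $u\colon W_Z\to G$ be the projection. It suffices to show that
$u_!J_*J^*\sF=0$.

We may replace $W_Z$ by $W'_Z$. Indeed, a $P$-torsor is a tower consisting of a flag
bundle, some $\Gm$-torsors and an affine bundle. For the flag bundle, the old direct
image is a summand of the new one. For the affine bundle, the two agree up to twist and
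shift. For a $\Gm$-torsor, the new direct image is the cone of a first Chern class
acting on the old one, up to twist and shift. That class is nilpotent, so the cone
vanishes only if the old direct image does.

The map $\varphi\mapsto\varphi(a)$ from $W'_Z$ to the vector bundle $\Hom(\sO^n,M_a)$
over $Z$ is smooth, as $M$ is globally generated. So, locally on $Z$, the motive
$J_*J^*\sF$ is the pullback of $\sG\boxtimes J_*\Lambda$ from $Z\times\Mat_n$. We show
that its direct image with compact supports vanishes at each point $(z,g)$ of
$Z\times G$. Let $\kappa$ be the residue field of this point.

The fibre over $(z,g)$ is empty or is a torsor under $\Hom(\sO^n,M(-N))$. In the second
case it is an affine bundle over a coset of $\Hom(\kappa^n,I)$ in $\Mat_n$, where
$I\subset M_a$ is the image of $H^0(M(-N))$. We have $I\ne0$, because $M$ has a line
bundle summand of degree at least $e/n\ge\deg N$.

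It remains to see that $p_!J_*\Lambda=0$ for
$p\colon\Mat_n\to\Hom(\kappa^n,M_a/I)$. The dual statement is $p_*J_!\Lambda=0$. Choose
a complement to $I$ and scale the $I$-component of a matrix to zero. This homotopy over
the target of $p$ preserves the locus $\det=0$, and contracts $\Mat_n$ onto a section
lying in that locus. Hence $p_*J_!\Lambda=0$.
\end{proof}

\subsection{The automorphic input}\label{sec:aut}
We now work over $\bar\eta\subset\C$, with constructible sheaves in place of motives. A
\emph{constituent} of a complex is a simple subquotient of one of its perverse
cohomology sheaves. The spectral argument below follows \cite[App.]{FGV}.

\begin{lem}\label{lem:aut}
Let $E$ be an irreducible local system of rank $n$ on $U$ which is a summand of
$R^ip_*\Lambda$, with $p\colon\sX\to U$ smooth and projective. There is a smooth
admissible $Z$, projective over $Q$, such that $K_Z$ has a direct summand
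$E^{(e)}\boxtimes A$, where $A$ is a shifted simple perverse sheaf with support $G$.
\end{lem}
\begin{proof}
Let $b\colon\mathrm{Fl}\to\mathrm{Hk}$ classify factorizations of $\varphi$ into $e$
modifications of length one. It maps to $U^e$. Laumon's sheaf $\sL_E$ is the
$S_e$-invariant part of $b_*E^{\boxtimes e}$ \cite{Lau}.

Let $R$ classify triples $(M,\varphi',\varphi)$ with $(M,\varphi')$ and $(M,\varphi)$ in
$\mathrm{Hk}$. Pull $\sL_E$ back to $R$ using $\varphi'$. Let $K$ be its direct image
with compact supports under
\[
R\to T_e\times G,\qquad
(M,\varphi',\varphi)\mapsto(\operatorname{div}\det\varphi,\ \varphi'^{-1}\varphi|_N).
\]
Then $K$ is a summand of a shift of $K_{Z_1}$. Here $Z_1$ is the torsor of bases of
$H^0(M)$ over $\sX^e\times_{U^e}\mathrm{Fl}$, mapped to $Q$ by
$\lambda=\varphi'^{-1}|_N$. The sheaf $\mathbf E=E^{(e)}[e]$ is perverse and simple,
being the middle extension of an irreducible local system.

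\emph{Step 1. On $T_e\times T_e\times G$, the complexes $K_{13}\otimes\mathbf E_2$ and
$\mathbf E_1\otimes K_{23}$ have a common constituent.} The indices denote pullbacks. By
\cite[\S\,6.1]{BBD}, we may check this for $\ell$-adic sheaves after specializing to
$\overline{\mathbb F}_p$. There $E$ is irreducible and tame. It descends to a Weil sheaf
over a finite field, over which we may assume $S$ is split. Let $\mathbb F_q$ be any
finite extension of that field.

Consider $L^2$-functions on the groupoid of bundles of rank $n$ on
$\PP^1_{\mathbb F_q}$ trivialized along $N$. For an effective divisor $D$ on $U$, let
$\mathbf T_D$ be the operator that sums over upper modifications with determinant
divisor $D$. Let $\mathbf A$ sum over all upper modifications of length $e$ over $U$,
weighted by the trace function of $\sL_E$. These operators and their transposes lie in
the spherical Hecke algebra of $U$, which acts by commuting bounded normal operators.

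For a lisse Weil sheaf $\tau$ on $U$, write
$L(U,\tau,t)=\sum_Da_\tau(D)t^{\deg D}$ for the expansion of its Euler product. In
degree $e$, the function $a_E$ is the trace function of $E^{(e)}$. Say that a Hecke
character $\xi$ has parameter $\tau$, of rank $n$, if $\xi(\mathbf T_D)=a_\tau(D)$ for
all $D$. The formula for the stalks of $\sL_E$ \cite{Lau,FGKV} and Cauchy's identity
then show that $\xi(\mathbf A)$ is the coefficient of $t^e$ in $L(U,E\otimes\tau,t)$.
For the transpose this gives
\begin{equation}\label{eq:RS}
\xi(\mathbf A^t)=q^{e(n-1)}\cdot
\bigl(\text{coefficient of $t^e$ in }L(U,E\otimes\tau^\vee,t)\bigr).
\end{equation}

By the spectral decomposition \cite[VI.2]{MW}, the spectral measure is carried by
characters of representations induced from cuspidal representations
$\pi_1\otimes\dots\otimes\pi_r$ of Levi subgroups with vectors of level $N$. By
Lafforgue's theorem \cite{Laf}, these characters have parameters $\tau$, and conductors
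match.

If $\pi_i$ has rank $n_i$, its conductor at a point of $S$ is at most $3nn_i$. To see
this, apply the local functional equation of \cite{GJ} to the characteristic function
of the congruence subgroup of level $3n$. Its Fourier transform is supported on
matrices with poles of order at most $3n$. So $\tau$ has Swan conductor at most $3n^2$
at each point of $S$.

Suppose $\tau$ is not geometrically isomorphic to $E$. Then $E\otimes\tau^\vee$ has
only an $H^1_c$. By the Grothendieck--Ogg--Shafarevich formula its dimension is at most
$n^2c+3n^3c<e$. So \eqref{eq:RS} is zero.

Otherwise $\tau=E\otimes\alpha^{\deg}$ for a scalar $\alpha$. We have
$L(U,\End E,t)=P_1(t)/(1-qt)$ with $\deg P_1<e$. Also $P_1(1/q)\neq0$, since $\End E$
is pure of weight $0$ and its $H^1_c$ has weights at most $1$. So
$\xi(\mathbf T_D\mathbf A^t)=\gamma\,a_E(D)$ for $\deg D=e$, where
$\gamma=q^{en}P_1(1/q)\ne0$ does not depend on $\alpha$. Therefore
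\begin{equation}\label{eq:proj}
\mathbf T_D\mathbf A^t=\gamma\,a_E(D)\,\Pi\qquad(\deg D=e),
\end{equation}
where $\Pi$ is an orthogonal projector independent of $D$.

Let $\delta$ be the characteristic function of $(\sO^n,1)$. By construction, the trace
of Frobenius on $K$ at $(D,g)$ is
\begin{equation}\label{eq:trace}
(\mathbf T_D\mathbf A^t\delta)(\sO^n,g)=\gamma\,a_E(D)\,(\Pi\delta)(\sO^n,g).
\end{equation}

We claim that this function is nonzero for some $q$. Choose $q$ such that $a_E(D)\ne0$
for some $D$ of degree $e$. By \cite{Laf} there is a unitary cuspidal representation
whose parameter is a twist of $E$. Its conductors are at most $n$, as $E$ is tame.

Take its newform, and translate it at $\infty$ by the diagonal matrix that compensates
for the double pole of $dx$. The result has level $N$, and its Whittaker function for
$dx$ is nonzero at $1$ \cite{JPSS}. So it is nonzero at some unipotent adelic matrix.
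We may take this matrix integral, because $H^1(\PP^1,\sO)=0$. Translating by it, we get
a cusp form of level $N$ that is nonzero at $(\sO^n,1)$.

The restriction of this form to bundles of degree $0$ has finite support, and is fixed
by $\Pi$ by \eqref{eq:proj}. It is not orthogonal to $\delta$. Hence
$(\Pi\delta)(\sO^n,1)=\|\Pi\delta\|^2\ne0$, which proves the claim.

By \eqref{eq:trace}, the two complexes in Step~1 have the same trace function for every
$q$, and it is not always zero. By Chebotarev's theorem they have the same nonzero class
in the Grothendieck group. So they share a constituent.

\emph{Step 2.} Step~1 gives constituents $B,B'$ of $K$ with
$B_{13}\otimes\mathbf E_2\cong\mathbf E_1\otimes B'_{23}$. Restrict the second variable
to a reduced divisor. This shows that $B\cong\mathbf E\boxtimes A$ for a simple
perverse sheaf $A$ on $G$.

For any admissible $Z_1$, each constituent of $K_{Z_1}$ is a constituent of some $K_Z$
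with $Z$ admissible, smooth and projective over $Q$. This follows by induction on
$\dim Z_1$ from equivariant compactification, equivariant resolution and the
localization triangles. By the decomposition theorem, we obtain such a $Z$ for which a
shift of $\mathbf E\boxtimes A$ is a summand of $K_Z$.

\emph{Step 3.} Choose a locally closed $C\subset G$ such that the multiplication
$\mu\colon C\times\operatorname{supp}A\to G$ is dominant and generically finite. Map
$C\times Z$ to $Q$ using the action of $G$. Then $K_{C\times Z}$ contains a shift of
$\mathbf E\boxtimes\mu_!(\Lambda\boxtimes A)$ as a summand, and the second factor is
generically nonzero. So $K_{C\times Z}$ has a constituent $\mathbf E\boxtimes A'$ with
$A'$ of support $G$. Apply the second paragraph of Step~2 once more.
\end{proof}

\subsection{From sheaves to motives}
The following use of semisimplicity is modelled on Andr\'e's deformation principle
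\cite{An}.

\begin{lem}\label{lem:lift}
Assume {\rm(B)}. Let $V$ be standard on an open subset $U$ of the affine line over a
field. Let $\sN$ be a shift of a Chow motive over $T_d$. Suppose that, in realization,
$V^{(d)}$ is a summand of a finite sum of shifts of $\sN$. Then $V^{(d)}$ is a summand
of $A\otimes\sN$ for some constructible motive $A$ over the ground field.
\end{lem}
\begin{proof}
First extend the ground field to $\C$. Put $\sM=V^{(d)}$ and
\[
A=\Gamma(T_d,\sHom(\sN,\sM)),\qquad C=A\otimes\Gamma(T_d,\sHom(\sM,\sN)).
\]
The shifts cancel in $C$, so $C$ has weights $\ge0$. Choose a map $C_0\to C$ from a
Chow motive, with cone of weights $\ge1$.

Composition gives a map $C\otimes\sM\to A\otimes\sN\to\sM$. At a reduced divisor $x$ it
gives a map $C\to\sM_x^\vee\otimes\sM_x$, whose target is a Chow motive. By hypothesis,
the identity lies in the image of $H^0(C)$. By strictness for mixed Hodge structures, it
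lies in the image of $W_0H^0(C)$, hence of $H^0(C_0)$.

Homological motives are semisimple, so the identity is the image of the class of some
map $\Lambda\to C_0$. This map defines $\theta\in\End(\sM)$ that factors through
$A\otimes\sN$ and is the identity on the realization of $\sM_x$.

We show that $\theta-1$ is nilpotent. Let $\nu\colon U^d\to T_d$ be the quotient map.
The scheme $\sX^d\times_{T_d}\sX^d$ is the union of the $S_d$-translates of
$\sX^d\times_{U^d}\sX^d$. So $\End(\nu_*V^{\boxtimes d})$ is a quotient of the crossed
product $\End(V^{\boxtimes d})\rtimes S_d$. Write $\theta-1=\sum_w\theta_w\,w$.

The group $S_d$ acts freely on $\nu^{-1}(x)$, so each $\theta_w$ is homologically
trivial. As $V^{\boxtimes d}$ is even, the $\theta_w$ lie in an $S_d$-stable nilpotent
ideal. Hence $\theta-1$ is nilpotent, and $\sM$ is a summand of $A\otimes\sN$.

By continuity and specialization, the splitting exists over a finite extension $F_1$ of
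the original field. To finish, replace $A$ by $A\otimes\Gamma(\Spec F_1,\Lambda)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:line}]
Let $r$ be the rank of $V$. Fix $e>4r^3c$ and put $d=re$. The realization of $V$ is a
sum of at most $r$ irreducible local systems $E_i$.

For $n\le r$, write $G_n$ for the group $G$ in rank $n$. Let $Z_n$ be the disjoint union
of the schemes given by Lemma~\ref{lem:aut} for the $E_i$ of rank $n$. It is defined
over a finite extension of $\eta$, and we regard it as an $\eta$-scheme.

The local ring of $\prod_nG_n$ at the generic point of its special fibre is
$O'=F'[s]_{(s)}$, with $F'/F$ purely transcendental. We pass from $O$ to $O'$. Let $K_n$
be the fibre of $K_{Z_n}$ at the tautological point of $G_n$. It is a Chow motive over
$T_e$. Its realization contains a shift of $E_i^{(e)}$ for every $E_i$ of rank $n$.

The realization of $V^{(d)}$ is a sum of terms $E_1^{(d_1)}*E_2^{(d_2)}*\cdots$ with
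$\sum d_i=d$. In each term some $d_i$ is at least $e$, and then $E_i^{(d_i)}$ is a
summand of $E_i^{(e)}*E_i^{(d_i-e)}$. By Lemma~\ref{lem:lift}, $V^{(d)}$ is a summand
of $A\otimes\bigoplus_nK_n*V^{(d-e)}$.

Extend $Z_n$ to an admissible scheme, projective over $Q$ and defined over $O$, by
taking its closure in an equivariant embedding. The maps $W'_{Z_n}\to W_{Z_n}$ and
$W'_{Z_n}\to Z_n$ are smooth. So $\Psi\Lambda$ on the special fibre of $W_{Z_n}$
satisfies the hypothesis of Lemma~\ref{lem:van}. It follows that $\Phi_a(\Psi K_n)=0$.

By (N2) and \eqref{eq:Phi}, $\Sym^d\Phi_a(\Psi V)$ vanishes over $F'$, and hence over
$F$.
\end{proof}

\section{Detecting nilpotence}\label{sec:nil}
From now on we assume (B). In this section we pass from standard coefficients to
arbitrary motives.

\subsection{Even generators}
For a field $F$, let $\sA(F)$ be the class of summands of finite sums of motives
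$\Psi V$, with $V$ standard over $F(s)$. Its members are even. It is stable under tensor
products, duals and Tate twists. The idea of generating motives by nearby cycles is due
to Ayoub \cite{Ay2}.

\begin{lem}\label{lem:gen}
The class $\sA(F)$ generates the constructible motives over $F$ as a thick subcategory.
\end{lem}
\begin{proof}
We first prove a claim by induction on $n$, for all fields $F$. \emph{Every smooth
connected $F$-variety of dimension $n$ has a dense open subset $X$ such that
$\Gamma_c(X,\Lambda)\to\Gamma(X,\Lambda)$ factors through $\Psi V[-n]$, with $V$
standard.} This is clear for $n=0$.

For $n>0$, choose a nonconstant function $x$ and apply the claim to its generic fibre
over $F(x)$. We get a standard motive $V_1$ over $F(s,x)$. It extends to a standard
motive on $\A^1_{F(s)}\setminus\{h=0\}$, for some $h\in F[s,x]$ not divisible by $s$.
Put
\[
h'=h\,(1+sx)+s,\qquad U=\A^1_O\setminus\{hh'=0\}.
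\]
The function $h/h'$ equals $1$ on $U_\sigma$. It has a zero or a pole at every point of
$\PP^1_\eta\setminus U_\eta$. Let $L$ be its Kummer motive for a character of large
prime order $r$, and put $V=\Gamma_c(U_\eta,V_1\otimes L)[1]$.

Compactify the family underlying $V_1$ over $\PP^1_\eta$, with normal crossing boundary.
For large $r$, the order of $h/h'$ along each boundary component is prime to $r$. So the
$!$-extension and the $*$-extension of $L$ agree there, and
$V=\Gamma(U_\eta,V_1\otimes L)[1]$. By weights, $V$ is a shift of a Chow motive. By
Artin vanishing, its realization is in degree $0$.

To see that $V$ is even, pass to $\bar\eta$ and choose a zero $a$ of $h'$. Write
$V_1\otimes L=V_2\otimes L'$, where $V_2$ is standard on $U_{\bar\eta}\cup\{a\}$ and
$L'$ is a nontrivial Kummer motive of $x-a$. Let $V_3$ be the pullback of $V_2$ to the
line $y^r=x-a$. Then $V[-1]$ is a summand of $\Phi_0(V_3)$. This is odd by
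Proposition~\ref{prop:line}, applied to a constant family. So $V$ is standard.

By (N1), the map $\Gamma_c(U_\sigma,\Psi V_1)\to\Gamma(U_\sigma,\Psi V_1)$ factors
through $\Psi V[-1]$. The same then holds for each open subset of $U_\sigma$. The
factorization on the generic fibre of $x$ spreads out over such a subset. This proves
the claim.

Now pass to the Verdier quotient by $\sA(F)$. Suppose that the motives of varieties of
dimension $<n$ vanish there. By resolution, $\Gamma_c(X,\Lambda)\to\Gamma(X,\Lambda)$
becomes invertible. By the claim it also becomes zero. So $\Gamma_c(X,\Lambda)$
vanishes in the quotient, and so do the motives of all varieties of dimension $n$.
\end{proof}

\subsection{Residue fields}
All rings in this subsection are $2$-periodic $E_\infty$-algebras over $\Lambda$. An
\emph{even field} is such a ring $L$ with $\pi_1L=0$ and $\pi_0L$ a field. Modules over
an even field are the same, up to homotopy, as $\mathbb Z/2$-graded vector spaces.

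For $x\in\pi_1R$, let $R/\!/x$ be the ring obtained by freely killing $x$. It is the
base change of $R$ along $\Lambda\oplus\Lambda x\to\Lambda$. In particular, the
$R$-module $R$ is an extension of $R/\!/x$ by a shift of $R/\!/x$. Part (1) below is the
construction of geometric points in \cite{BSY}.

\begin{lem}\label{lem:fields}
{\rm(1)} Let $z$ be a map of perfect $R$-modules that is not $\otimes$-nilpotent. There
is a map $R\to L$ to an even field with $z\otimes L\ne0$.

{\rm(2)} Let $R\to L_1$ and $R\to L_2$ be maps to even fields, both injective on
$\pi_0$. For a map $z$ of $R$-modules, $z\otimes L_1=0$ if and only if
$z\otimes L_2=0$.
\end{lem}
\begin{proof}
(1) We may write $z\colon R\to M$. Let $M_\infty$ be the colimit of the powers
$M^{\otimes m}$ along $z$. Then $z\otimes R'$ is $\otimes$-nilpotent if and only if
$M_\infty\otimes R'=0$.

Non-vanishing of $M_\infty\otimes R'$ is preserved by filtered colimits in $R'$, by
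compactness. It is preserved by killing an odd class. For an even class, it is preserved
either by killing it or by inverting it. Transfinite iteration gives $L$.

(2) After localizing, we may assume that $\pi_0R$ is a field. Let $0\ne x\in\pi_1R$.
Both maps extend to $R/\!/x$, which is therefore nonzero.

The module $R/\!/x$ has an exhaustive increasing filtration with quotients $R[2i]$ for
$i\ge0$. The first differential of its spectral sequence is multiplication by $x$. This
is injective on the even part of $R[2i]$ for $i\geq1$. So $\pi_0R\to\pi_0(R/\!/x)$ is
surjective, hence bijective.

Iterating, we find that both maps factor through one even field $L_0$. Base change from
$L_0$ to $L_i$ is faithful, which proves the lemma.
\end{proof}

\subsection{Nearby cycles and nilpotence}
Let $K=k(t)$, let $\pi\colon\Spec K\to\Spec k$ be the projection, and let $\Psi_0$ denote
nearby cycles at $t=0$.

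\begin{prop}\label{prop:nil}
Let $z$ be a map of constructible motives over $K$. If $\Psi_0z=0$, then $z$ is
$\otimes$-nilpotent.
\end{prop}
\begin{proof}
\emph{Step 1.} Let $A=\Psi V$, with $V$ standard over $K(s)$. It extends to a dualizable
motive on every small enough open $U\subset\A^1_k$. The fibre of the counit
$\pi^*\pi_*A\to A$ is the colimit over $U$ of the fibres of the restriction maps
$\Gamma(U_K,A)\to A_t$, where $t\in U(K)$ is the tautological point.

Up to a twist and an even shift, each of these fibres is dual to $\Phi_t(\Psi V^\vee)$.
So it is odd, by Proposition~\ref{prop:line} with $F=K$. Thus, for every $A\in\sA(K)$,
the fibre of the counit is a summand of a filtered colimit of odd motives.

\emph{Step 2.} An even motive $A$ of rank $n$ is the image of the standard
representation under a symmetric monoidal functor from the derived category of $\GL_n$,
and this functor is unique \cite[Thm.~3.1]{Iw}. Let $\sR_A$ be the image of the regular
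representation. It is a commutative algebra with $\Lambda$ as a summand, and
$A\otimes\sR_A$ is free over $\sR_A$. If $A\in\sA(K)$, then $\sR_A$ is a direct sum of
members of $\sA(K)$.

Suppose that $z$ is not $\otimes$-nilpotent. This remains so after base change to the
tensor product of all the $\sR_A$ with $A\in\sA(K)$, made $2$-periodic. By
Lemma~\ref{lem:gen}, modules over this algebra are generated by the unit, so they are
the modules over an $E_\infty$-ring. Lemma~\ref{lem:fields}(1) now gives an even field
$L$ and a colimit-preserving symmetric monoidal functor
\[
\omega_1\colon\DM(K)\to\Mod(L)\qquad\text{with }\omega_1(z)\ne0 .
\]
Put $\omega_2=\omega_1\pi^*\Psi_0$. Then $\omega_2(z)=0$ and
$\omega_2\pi^*=\omega_1\pi^*$.

\emph{Step 3.} Choose $A\in\sA(K)$, of rank $n$ say, which generates the source and the
target of $z$. Put $\sR=\sR_A$ and $R=\omega_1(\pi^*\pi_*\sR)=\omega_2(\pi^*\pi_*\sR)$.
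For $i=1,2$ we have $\omega_i(A)\cong L^n$, since $A$ is even. So the counit gives maps
\[
R\longrightarrow\omega_i(\sR)\cong L[\GL_n].
\]
By Step~1, their fibres have only odd homotopy. Hence both maps are injective on
$\pi_0$. Let $L_i$ be the even field of fractions of $\omega_i(\sR)$.

The source and the target of $z\otimes\sR$ lie in the thick subcategory of
$\sR$-modules generated by $\sR$. So $z\otimes\sR$ is the base change of
$\pi^*\pi_*(z\otimes\sR)$ along the counit $\pi^*\pi_*\sR\to\sR$. The functors $\omega_1$
and $\omega_2$ send $\pi^*\pi_*(z\otimes\sR)$ to the same map $\zeta$ of $R$-modules,
and
\[
\omega_i(z)\otimes_LL_i=\zeta\otimes_RL_i .
\]
This is nonzero for $i=1$ and zero for $i=2$, contrary to Lemma~\ref{lem:fields}(2).
\end{proof}

\section{Morse functions and cells}\label{sec:main}
This section proves the results of the introduction. Until \S\,\ref{sec:last}, the
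ground field $k$ is algebraically closed. Let $j\colon\Gm\to\A^1$ be the inclusion.

The functor $\Gamma(\A^1,j_!-)$ is the fibre functor of Deligne and Katz for
multiplicative convolution \cite{Ka}. The use of a large symmetric power to remove all
vanishing cycles goes back to Deligne.

\subsection{Dualizable motives on the torus}
For local systems the next lemma follows from contractibility of a ray. For motives we
replace the contraction by a degeneration.

\begin{lem}\label{lem:torus}
If $\sG$ is dualizable on $\Gm$, then $\Gamma(\A^1,j_!\sG)=0$.
\end{lem}
\begin{proof}
Put $\sB=j_!\sG$ and $M=\Gamma(\A^1,\sB)$. Use coordinates $(x,t)$ on $\A^1\times\A^1$.
Let $p$ be the projection to $t$, and write $\sB(x)$ and $\sB(tx)$ for the two
pullbacks of $\sB$. Over $t\ne0$, let
\[
E=p_*\sHom(\sG(tx),\sG(x)),
\]
where the direct image is taken from $\Gm\times\Gm$. Let
$\epsilon\colon M\to\sB(tx)$ be the pullback of the counit. The composite
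\[
p^*E\otimes M\xrightarrow{1\otimes\epsilon}p^*E\otimes\sB(tx)\longrightarrow\sB(x)
\]
on $\A^1\times\Gm$ is adjoint to a map $\beta\colon E\otimes M\to M$ over $\Gm$.

The map $\epsilon$ is defined at $t=0$ as well. Its target vanishes there, and its
source is constant. So $\Psi_0\epsilon=0$ by (N3), and hence $\Psi_0\beta=0$. By
Proposition~\ref{prop:nil}, $\beta$ is $\otimes$-nilpotent at the generic point.
Therefore $\Psi_1\beta$, its nearby cycles at $t=1$, is $\otimes$-nilpotent.

We claim that $\Psi_1E\to\Gamma(\Gm,\sHom(\sG,\sG))$ is invertible. By proper base
change, this is a local question at $x=0$ and at $x=\infty$. The two cases are
symmetric.

Near $x=0$, both $\sG$ and $\sG^\vee$ lie in the thick subcategory generated by twists
of motives $g_*\Lambda$. Here $g\colon Y\to\A^1$ is projective, $Y$ is smooth, and
$g^{-1}(0)$ has normal crossing support. For two such maps $g$ and $g'$, the relevant
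family is
\[
\{g'(y')=t\,g(y)\}\subset Y\times Y'\times\Gm .
\]
Over $x=0$, the function $g'$ is a nonconstant monomial in suitable \'etale
coordinates. Rescaling one coordinate by a root of $t$ makes the family, with its
boundary, \'etale locally constant in $t$. This proves the claim.

So $\Psi_1\beta$ is the action of $\Gamma(\Gm,\sHom(\sG,\sG))$ on $M$. It is split by
the identity of $\sG$. Hence a tensor power of $M$ is zero, and $M=0$ because $M$ is
dualizable.
\end{proof}

\subsection{The Morse theorem}
\begin{proof}[Proof of Theorem~\ref{thm:morse}]
Let $X^\circ=\bar X\setminus(D_0\cup D_\infty)$. Let $\sF$ be the extension of
$\Lambda[n]$ from $X^\circ$ to $\bar X$, by zero across $D_0$ and by direct image across
$D_\infty$. The two extensions commute, since the boundary has normal crossings. So
$\sF$ vanishes on $D_0$, and
\[
M:=h(\bar X\setminus D_\infty,D_0\setminus D_\infty)[n]
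=\Gamma(\bar X,\sF)=\Gamma(\bar X\setminus D_\infty,\sF).
\]

Write $f=s_0/s_\infty$, where $s_0$ and $s_\infty$ are sections of a line bundle with
divisors $D_0$ and $D_\infty$. Put $d=m+1$ and
\[
W=\Bigl\{(x_1,\dots,x_d,t)\in\bar X^d\times\A^1:\
\prod_is_0(x_i)=t\prod_is_\infty(x_i)\Bigr\}.
\]
The projection $\mu\colon W\to\A^1$ is proper. Let $\sF_W$ be the pullback of
$\sF^{\boxtimes d}$ to $W$. The scheme $W$ contains $(\bar X\setminus D_\infty)^d$ as an
open subset. By the K\"unneth formula, the composite
\[
M^{\otimes d}=\Gamma(\bar X^d,\sF^{\boxtimes d})\to\Gamma(W,\sF_W)\to
\Gamma((\bar X\setminus D_\infty)^d,\sF^{\boxtimes d})=M^{\otimes d}
\]
is the identity. Both maps are $S_d$-equivariant.

The motive $\sF_W$ vanishes over $t=0$. So the sign-isotypic part of $\mu_*\sF_W$ is
$j_!\sG$ for a constructible motive $\sG$ on $\Gm$, and $\wedge^dM$ is a summand of
$\Gamma(\A^1,j_!\sG)$. By Lemma~\ref{lem:torus} and (N3), it suffices to show that $\sG$
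has no vanishing cycles.

Consider a point of $W$ with $t\ne0$. Suppose first that it lies outside $(X^\circ)^d$.
Near its image in $\bar X^d$, choose \'etale coordinates in which the boundary is a
union of coordinate hyperplanes and $\prod f(x_i)$ is a nonconstant Laurent monomial.
Rescaling one boundary coordinate by a root of $t$ preserves $\sF^{\boxtimes d}$. It
makes $(W,\sF_W)$ \'etale locally constant in $t$, so there are no vanishing cycles at
this point.

On $(X^\circ)^d$ we have $\mu=\prod f(x_i)$. Its critical points are the $d$-tuples of
critical points of $f$, and they are nondegenerate. At each of them the motive of
vanishing cycles is that of a nondegenerate quadratic form. This is a shifted Tate
twist of $\Lambda$, so its endomorphisms are scalars, which can be computed in
realization.

Since $d>m$, each critical $d$-tuple is fixed by a transposition. The transposition
exchanges two blocks of $n$ Morse coordinates, so it acts on the vanishing sphere by
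$(-1)^n$. It also acts on $\Lambda[n]\otimes\Lambda[n]$ by $(-1)^n$. So it acts
trivially on the vanishing cycles of $\sF_W$ at that point. Hence the sum of the
vanishing cycles over each $S_d$-orbit has no sign-isotypic part. Since $\mu$ is proper,
$\sG$ has no vanishing cycles.
\end{proof}

\subsection{The basic lemma}\label{sec:last}
\begin{proof}[Proof of Theorem~\ref{thm:cells}]
The case $n=0$ is clear, so let $n\geq1$. Choose $g\in\sO(X)$ that vanishes on $Z$, on
the singular locus and on the components of dimension $<n$, but on no component of
dimension $n$. In the smooth case with $Z=\emptyset$, take $g=1$.

Embed $X$ in $\A^N$. Choose a smooth compactification $\bar X$ of $\{g\ne0\}$, with
simple normal crossing boundary, that maps to $\PP^N$. Let $D_\infty$ be the preimage of
the hyperplane at infinity.

Let $\lambda$ be a general affine-linear function, and put $f=g\lambda^r$. If $g=1$,
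take $r=1$. Otherwise take $r$ so large that $f$ has a pole along every component of
$D_\infty$; this bound does not depend on $\lambda$. The other boundary components are
zeros of $f$. By Bertini's theorem, the divisor of $f$ has simple normal crossing
support.

The critical points of $f$ on $\{g\lambda\ne0\}$ are zeros of the form
$\lambda\,dg/g+r\,d\lambda$. These forms depend linearly on $\lambda$ and generate
$\Omega^1$ on $\{g\neq0\}$. So the zeros are simple for general $\lambda$, and the
critical points are nondegenerate.

Put $Y=\{g\lambda=0\}\subset X$. The map $\bar X\setminus D_\infty\to X$ is proper, and
is an isomorphism over $X\setminus Y$. Hence
\[
h(X,Y)=h(\bar X\setminus D_\infty,D_0\setminus D_\infty).
\]
Now apply Theorem~\ref{thm:morse} to each component of $\bar X$ over the algebraic
closure of the ground field.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:filt}]
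The filtration comes from Theorem~\ref{thm:cells} by descending induction, and (1) is
\cite[Prop.~9.1.14]{AK}. A mixed Weil cohomology defines a tensor functor from
constructible motives to graded vector spaces \cite{CD}. A graded vector space with a
vanishing exterior power lies in even degrees. Its dimension then equals the categorical
dimension of $M_i$, which does not depend on $H$. This proves (2).
\end{proof}

\end{document}
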